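\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{THM}{Theorem}
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{QUE}{Question}
\theoremstyle{definition}
\newtheorem{DEFN}[THM]{Definition}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\cP{\mathcal{P}}
\newcommand\cM{\mathcal{M}}
\newcommand\co{\colon}
\newcommand\abs[1]{\lvert #1\rvert}
\newcommand\form[1]{\langle #1\rangle}

\begin{document}
\title[Doubles along arbitrary subgroups]{Surface subgroups of doubles of free groups along arbitrary finitely generated subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A question of Gromov asks for a hyperbolic surface subgroup in each one-ended word-hyperbolic group. We answer it for doubles of free groups with no restriction on the ranks of the edge groups. More precisely, a double of a free group along finitely generated subgroups is either free or contains a closed surface group, which can be taken quasiconvex when the double is word-hyperbolic. We also prove the Tiling Conjecture when (1) no generator occurs more than four times, or (2) all generators occurring at least four times occur equally often.
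\end{abstract}
\maketitle

\section{Introduction}

Throughout, $F$ is a free group of finite rank. By a \emph{surface group} we mean the fundamental group of a closed orientable surface of positive genus, and we call it \emph{hyperbolic} if the genus is at least two. Let $\cP=(P_1,\ldots,P_r)$, $r\ge1$, be a list of finitely generated subgroups of $F$. Join two copies of $F$ by $r$ edges, and let the $i$-th edge identify the two copies of $P_i$. The fundamental group $D(\cP)$ of this graph of groups is the \emph{double of $F$ along $\cP$}. We do not assume that the $P_i$ are cyclic.

Doubles have long served as a test case for the following problem.

\begin{QUE}[Gromov~\cite{Gromov}]\label{que:gromov}
Must a one-ended word-hyperbolic group contain a hyperbolic surface group?
\end{QUE}

The answer is known to be positive for word-hyperbolic groups in each of the classes below.
\begin{enumerate}
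\item Coxeter groups~\cite{GLR} and closed hyperbolic $3$-manifold groups~\cite{KM}.
\item Random groups~\cite{CWrandom} and random graphs of free groups~\cite{CalWil}.
\item Graphs of free groups with cyclic edge groups~\cite{Wilton}.
\item Doubles $D(\cP)$ with nonzero second rational homology~\cite{CW}.
\end{enumerate}
Wilton's theorem (3) was preceded by results of Calegari~\cite{Calegari}, Gordon and Wilton~\cite{GW}, and Kim and Wilton~\cite{KW}. It was also preceded by the theorems of Kim and Oum~\cite{KO}, who treated doubles along cyclic subgroups when $F$ has rank two, or when the amalgamating words are minimal and use all generators equally often.

The results (3) and (4) leave the following case open.

\begin{QUE}\label{que:double}
Must a one-ended word-hyperbolic double contain a hyperbolic surface group when the edge groups are noncyclic and the second homology vanishes?
\end{QUE}

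Our first theorem answers Question~\ref{que:double}, and hence Question~\ref{que:gromov} for all doubles. We call $\cP$ a \emph{free factor system} if
\[
F=g_1P_1g_1^{-1}\ast\cdots\ast g_rP_rg_r^{-1}\ast L
\]
for some $g_1,\ldots,g_r\in F$ and some $L\le F$.

\begin{THM}\label{thm:main}
For a finite list $\cP$ of finitely generated subgroups of $F$, the following are equivalent.
\begin{enumerate}
\item $D(\cP)$ is not free.
\item $\cP$ is not a free factor system.
\item Some finite-index subgroup of $D(\cP)$ has nonzero second rational homology.
\item $D(\cP)$ contains a surface group.
\end{enumerate}
If these conditions hold and $D(\cP)$ is word-hyperbolic, then $D(\cP)$ contains a quasiconvex hyperbolic surface group.
\end{THM}

Hyperbolic surface groups can also be detected in many doubles that contain $\Z^2$. Recall that a list $(M_1,\ldots,M_s)$ is \emph{malnormal} if $M_i\cap gM_jg^{-1}\ne1$ implies $i=j$ and $g\in M_i$.

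\begin{THM}\label{thm:hyperbolic}
Let $\cM$ be a finite malnormal list of finitely generated subgroups of $F$, and form $\cP$ by replacing each member of $\cM$ with one or more of its finite-index subgroups. Then $D(\cP)$ contains a hyperbolic surface group if and only if $\cM$ is not a free factor system.
\end{THM}

Up to conjugating its members, every list of infinite cyclic subgroups has this form. So Theorem~\ref{thm:hyperbolic} contains both main theorems of~\cite{KO}. For cyclic edge groups, Theorems~\ref{thm:main} and~\ref{thm:hyperbolic} follow from Wilton's work, which is one of our inputs.

Kim and Oum obtained their theorems by proving cases of the \emph{Tiling Conjecture}~\cite{KW,KO}, which asserts that a minimal diskbusting list of cyclically reduced words in a nonabelian free group is polygonal. The terms are recalled in Section~\ref{sec:tiling}. This conjecture asks for more than Wilton's theorem provides, and it is still open. Our last theorem enlarges the range in which it is known.

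\begin{THM}\label{thm:tiling}
Let $U$ be a minimal diskbusting list of cyclically reduced words in a free group of rank $n>1$. Then $U$ is polygonal if either
\begin{enumerate}
\item no generator occurs more than four times in $U$, or
\item all generators that occur at least four times in $U$ occur equally often.
\end{enumerate}
\end{THM}

Here occurrences of $a$ and $a^{-1}$ are counted together. Part (2) contains the regular case of~\cite{KO}. The two parts together contain the recent theorem of Le and Tran~\cite{LT} on lists of total length at most $2n+4$. Indeed, every generator occurs at least twice, so if one generator in such a list occurs five or more times, then the others occur at most three times.

The paper is organized as follows. Section~\ref{sec:essential} reviews essential surfaces. In Section~\ref{sec:homology} we show that a non-free double has second homology in a finite cover. A theorem of Ascari~\cite{Ascari} supplies an element that is primitive in the edge group but not in $F$, and Wilton's theorem supplies a homology class supported on the lifts of this element. The key observation is that primitivity keeps this class alive when the cyclic subgroup is enlarged to the whole edge group. In Section~\ref{sec:extremal}, the linear programming method of Calegari and Walker~\cite{CW} turns the class into a surface. These three ingredients are due to the authors named; our contribution to Theorem~\ref{thm:main} is the link between them. Section~\ref{sec:tiling} is independent of the earlier sections, and deduces Theorem~\ref{thm:tiling} from polyhedral theorems of Edmonds and Johnson and of Seymour.

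\section{Doubles and Essential Surfaces}\label{sec:essential}

\subsection{Doubles as square complexes}
For an oriented edge $e$ of a graph, we write $o(e)$ for its initial vertex and $\bar e$ for its reverse. Homology has rational coefficients. We use the following facts from~\cite{Stallings}.
\begin{itemize}
\item An immersion of graphs is $\pi_1$-injective on each component.
\item Given a finite connected graph $\Gamma$ with $\pi_1\Gamma=F$, the list $\cP$ is \emph{represented} by an immersion $f\co\Theta\to\Gamma$ of finite graphs. This means that $\Theta$ has $r$ components, carrying $P_1,\ldots,P_r$ up to conjugacy.
\item (Hall's theorem.) An immersion of a finite connected graph into $\Gamma$ extends to a finite connected covering of $\Gamma$.
\end{itemize}

Let $X(f)$ be obtained from $\Gamma\times\{0,1\}$ by attaching $\Theta\times[0,1]$ along $f$ at both ends. This is a square complex with fundamental group $D(\cP)$. The link of a vertex $(x,i)$ is bipartite. One class consists of the oriented edges of $\Gamma$ starting at $x$, and the other consists of the vertices in $f^{-1}(x)$. Each oriented edge $e$ of $\Theta$ starting over $x$ contributes an edge joining $f(e)$ to $o(e)$. Since $f$ is an immersion, the link has no parallel edges. Thus $X(f)$ is non-positively curved, and in particular aspherical.

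A finite connected covering $\hat\Gamma\to\Gamma$ pulls $f$ back to an immersion
\[
\hat f\co\hat\Theta=\hat\Gamma\times_\Gamma\Theta\to\hat\Gamma,
\]
which we call a \emph{finite cover of $f$}. The complex $X(\hat f)$ is a finite connected cover of $X(f)$, and the Mayer--Vietoris sequence gives
\begin{equation}\label{eq:h2}
H_2(X(\hat f))\cong\ker\bigl(\hat f_*\co H_1(\hat\Theta)\to H_1(\hat\Gamma)\bigr).
\end{equation}

We write $\tilde\Gamma$ for the universal cover of $\Gamma$, and put $\tilde\Theta=\tilde\Gamma\times_\Gamma\Theta$. The components of $\tilde\Theta$ are trees, and as an $F$-set they are identified with $\coprod_iF/P_i$.

\subsection{Essential surfaces}
A \emph{surface over $f$} is a compact surface $S$ together with maps $g\co S\to\Gamma$ and $h\co\partial S\to\Theta$ satisfying $g|_{\partial S}=f\circ h$. If $S$ is connected, then a lift of $g$ to the universal cover $\tilde S$ induces a map $\partial\tilde S\to\tilde\Theta$, equivariant with respect to $g_*\co\pi_1S\to F$.

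\begin{DEFN}[\cite{Wilton}]
A connected surface $S$ over $f$, with nonempty boundary and not a disk, is \emph{essential} if $g_*$ is injective and distinct components of $\partial\tilde S$ map into distinct components of $\tilde\Theta$.
\end{DEFN}

A connected finite cover of an essential surface is essential. An essential surface over a finite cover of $f$ is essential over $f$. The next lemma records two standard uses of such surfaces; compare~\cite{CalWil,Wilton}.

\begin{LEM}\label{lem:essential}
Let $S$ be an orientable essential surface over $f$.
\begin{enumerate}[(i)]
\item Some finite cover of $f$ is not injective on $H_1$.
\item Let $\Sigma$ be the double of $S$ along its boundary. Then $\pi_1\Sigma$ embeds in $D(\cP)$. The image is quasiconvex if $D(\cP)$ is word-hyperbolic.
\end{enumerate}
\end{LEM}

\begin{proof}
Let $K=g_*\pi_1S$, let $\Gamma_K=K\backslash\tilde\Gamma$, and let $\Theta_K=K\backslash\tilde\Theta$. The lift $S\to\Gamma_K$ is a homotopy equivalence. The map $\pi_0(\partial\tilde S)\to\pi_0(\tilde\Theta)$ is a $K$-equivariant injection, so it is injective on orbits and preserves stabilizers. Hence $\partial S\to\Theta_K$ is a homotopy equivalence onto a union of components.

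Choose a finite connected subgraph $\Lambda\subseteq\Gamma_K$ containing the image of $S$. Let $\Xi$ be the union of the components of $\Lambda\times_\Gamma\Theta$ that meet the image of $\partial S$. Inclusions of subgraphs are $\pi_1$-injective, so both $S\to\Lambda$ and $\partial S\to\Xi$ are homotopy equivalences.

For (i), embed $\Lambda$ in a finite cover $\hat\Gamma$ by Hall's theorem. Then $\Xi$ is a subgraph of $\hat\Theta$. So $[\partial S]$ is nonzero in $H_1(\hat\Theta)$, while its image in $H_1(\hat\Gamma)$ is zero.

For (ii), let $f'\co\Xi\to\Lambda$ be the projection. Then $X(f')$ is homotopy equivalent to $\Sigma$. The map $X(f')\to X(f)$ is injective on links, because $\Lambda\to\Gamma$ is an immersion and $\Xi$ lies in the fiber product.

We check that the image of each link is a full subgraph. Let $v$ be an oriented edge of $\Lambda$ starting at $\lambda$, and let $(\lambda,y)$ be a vertex of $\Xi$. Suppose that their images are adjacent in the link of $X(f)$. Then some edge $e$ of $\Theta$ with $o(e)=y$ has the same image in $\Gamma$ as $v$. The edge $(v,e)$ of the fiber product starts at $(\lambda,y)$, so it belongs to $\Xi$, as required.

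It follows that $X(f')\to X(f)$ is a local isometry~\cite{HW}. By~\cite[Proposition~II.4.14]{BH}, it is $\pi_1$-injective and lifts to an isometric embedding of universal covers. As $X(f')$ is compact, this proves (ii).
\end{proof}

\section{Homology of Finite Covers}\label{sec:homology}

An element of a free group is \emph{primitive} if it belongs to a basis. We need two known results.

\begin{THM}[Ascari~{\cite[Theorem 4.1]{Ascari}}]\label{thm:ascari}
Let $P\le F$ be finitely generated. If every primitive element of $P$ is primitive in $F$, then $P$ is a free factor of $F$.
\end{THM}

The second is the case of one word in Wilton's theorem on irreducible graph pairs.

\begin{THM}[Wilton~{\cite[Theorem F]{Wilton}}]\label{thm:wilton}
Let $A$ be a free group of finite rank at least two, and suppose that $w\in A$ lies in no proper free factor. Then there is an essential surface over an immersion representing $\form{w}\le A$.
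\end{THM}

\begin{LEM}\label{lem:cyclic}
Let $c\co C\to\Gamma$ be an immersed circle representing an element $w\in F$ that is neither trivial nor primitive. Then some finite cover of $c$ is not injective on $H_1$.
\end{LEM}

\begin{proof}
Suppose first that $w$ is a proper power. Then $c\circ\rho=c$ for a nontrivial rotation $\rho$ of $C$. By Hall's theorem, $c$ lifts to an embedding of $C$ in a finite cover $\hat\Gamma$. The graphs of the identity and of $\rho$ are distinct components of $C\times_\Gamma C\subseteq\hat C$. They have the same image in $H_1(\hat\Gamma)$.

Otherwise, let $A$ be a free factor of least rank containing $w$. Since $w$ is neither primitive nor a proper power, $A$ has rank at least two. So Theorem~\ref{thm:wilton} gives an essential surface for $\form{w}\le A$. The maps $A\to F$ and $A/\form{w}\to F/\form{w}$ are injective, so this surface is also essential over $c$. Pass to its orientable double cover if necessary, and apply Lemma~\ref{lem:essential}(i).
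\end{proof}

The following proposition is the step from cyclic edge groups to arbitrary ones.

\begin{PROP}\label{prop:homology}
Let $f\co\Theta\to\Gamma$ represent a list $\cP$ that is not a free factor system. Then some finite cover of $f$ is not injective on $H_1$.
\end{PROP}

\begin{proof}
Assume first that $r=1$. By Theorem~\ref{thm:ascari}, there is a primitive element $w$ of $P_1$ that is not primitive in $F$. Represent it by an immersed circle $C\to\Theta$. Lemma~\ref{lem:cyclic} gives a finite cover $\hat\Gamma$ for which the composition
\[
H_1(\hat C)\longrightarrow H_1(\hat\Theta)\longrightarrow H_1(\hat\Gamma)
\]
is not injective.

Since $w$ is primitive in $\pi_1\Theta$, the map $C\to\Theta$ is, up to homotopy equivalence, the inclusion of one circle in a bouquet of circles. Its pullback $\hat C\to\hat\Theta$ is therefore, up to homotopy equivalence, the inclusion of a subgraph. So the first arrow is injective, and the second is not.

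Now let $r$ be arbitrary. Choose a vertex $y_i$ in the $i$-th component of $\Theta$. For each $i\ge2$, add to $\Theta$ a new edge from $y_1$ to $y_i$, and add to $\Gamma$ a new edge from $f(y_1)$ to $f(y_i)$. This extends $f$ to an immersion $f^+\co\Theta^+\to\Gamma^+$ with $\Theta^+$ connected. After replacing the $P_i$ by conjugates, the fundamental groups of $\Gamma^+$ and $\Theta^+$ are
\[
F^+=F\ast\form{s_2,\ldots,s_r},\qquad
P^+=P_1\ast s_2P_2s_2^{-1}\ast\cdots\ast s_rP_rs_r^{-1}.
\]

Suppose that $P^+$ is a free factor of $F^+$. Then $F^+$ has a free product decomposition in which $P_1,s_2P_2s_2^{-1},\ldots,s_rP_rs_r^{-1}$ are distinct factors. The subgroup $F$ contains the conjugate $P_i$ of the $i$-th factor. By the Kurosh subgroup theorem, $F$-conjugates of $P_1,\ldots,P_r$ occur as distinct factors in a free product decomposition of $F$. This contradicts the hypothesis.

The case $r=1$ thus gives a finite cover of $f^+$ and a nonzero $1$-cycle $z$ in $\hat\Theta^+$ whose image in $\hat\Gamma^+$ is the zero chain. Each lift of a new edge of $\Gamma^+$ has exactly one preimage in $\hat\Theta^+$. Hence $z$ vanishes on all lifts of new edges. Choose a component $\hat\Gamma$ of the preimage of $\Gamma$ over which $z$ is nonzero. The part of $z$ over $\hat\Gamma$ is a nonzero element of the kernel of $H_1(\hat\Theta)\to H_1(\hat\Gamma)$.
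\end{proof}

\section{Extremal Surfaces and Proofs of Theorems~\ref{thm:main} and~\ref{thm:hyperbolic}}\label{sec:extremal}

\subsection{From homology to essential surfaces}
The next proposition is due to Calegari and Walker~\cite[Section 3]{CW}, in the language of the relative Gromov norm. We give a proof in order to have it in the exact form required by Lemma~\ref{lem:essential}.

\begin{PROP}\label{prop:extremal}
If $f_*\co H_1(\Theta)\to H_1(\Gamma)$ is not injective, then there is an orientable essential surface over $f$.
\end{PROP}

Fix a nonzero integral class $\alpha\in\ker f_*$. An oriented surface $S$ over $f$, possibly disconnected, has \emph{degree} $m\ge1$ if $h_*[\partial S]=m\alpha$. Such surfaces exist, since a null-homologous collection of loops in $\Gamma$ bounds a surface. Let $\chi^-(S)$ be the sum of the Euler characteristics of those components for which it is negative, and put
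\[
\mu=\inf\bigl\{-\chi^-(S)/m : m\ge1,\ S\text{ has degree }m\bigr\}.
\]

\begin{LEM}\label{lem:attained}
The infimum $\mu$ is attained by a surface with no closed components, each of whose boundary circles is immersed in $\Theta$.
\end{LEM}

\begin{proof}
Define a finite directed graph $R$ as follows. Its vertices are the ordered pairs $(e,e')$ of oriented edges of $\Theta$ with $f(e)=f(e')$. There is an arrow from $(e,e')$ to $(d,d')$ when $o(d)=o(e')$ and $d\ne e'$. Since $f$ is an immersion, $R$ has no loops.

Introduce a variable $x_C\ge0$ for each simple directed cycle $C$ of $R$, and write $y(e,e')=\sum_{C\ni(e,e')}x_C$. Consider the equations
\begin{equation}\label{eq:lp}
y(e,e')=y(\bar e',\bar e)\ \text{ for all }(e,e'),\qquad
\sum_{(e,e')}y(e,e')\,e=m\alpha.
\end{equation}
The second is an equation of $1$-chains, with $\bar e=-e$. Put
\[
\kappa(x)=\sum_C\bigl(\abs{C}/2-1\bigr)x_C.
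\]
Every coefficient of $\kappa$ is nonnegative, because $\abs{C}\ge2$.

We first show that a surface $S$ of degree $m$ yields an integral solution of~\eqref{eq:lp} with $\kappa(x)\le-\chi^-(S)$. Cap off the boundary circles that are null-homotopic in $\Theta$, and then discard closed components. This preserves the degree and does not increase $-\chi^-$. No disk remains, as $f$ is $\pi_1$-injective. After a homotopy, $h$ is an immersion and $g$ is transverse to the midpoints of the edges of $\Gamma$.

The preimage of these midpoints consists of some circles and $a$ arcs. Cut $S$ along the arcs to get a surface $S_0$, and let $p$ be the number of its boundary circles. Since $S_0$ has no closed components,
\[
-\chi^-(S)=-\chi(S)=a-\chi(S_0)\ge a-p.
\]

Follow a boundary circle of $S_0$ in its orientation. It reaches a copy of an arc along the first half of an oriented edge $e$ of $\Theta$. It leaves that copy backwards along the first half of an oriented edge $e'$ with $f(e')=f(e)$. Label this copy $(e,e')$. The other copy of the same arc then has label $(\bar e',\bar e)$.

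As $h$ is an immersion, the labels along each boundary circle form a nonempty closed walk in $R$. Split these $p$ walks into simple cycles, and let $x_C$ count the occurrences of $C$. Then~\eqref{eq:lp} holds. Moreover $\sum\abs{C}x_C=2a$ and $\sum x_C\ge p$, so $\kappa(x)\le a-p$.

Conversely, let $x$ be a nonnegative integral solution of~\eqref{eq:lp}. For each $C$, take $x_C$ oriented polygons with $2\abs{C}$ sides, and label alternate sides by the vertices of $C$ in order. Map the side labeled $(e,e')$ to the midpoint of $f(e)$. Map the unlabeled side between $(e,e')$ and $(d,d')$ to the path in $\Theta$ from the midpoint of $e'$, through $o(e')=o(d)$, to the midpoint of $d$. The resulting loop in $\Gamma$ backtracks along each half-edge, so the map to $\Gamma$ extends over the polygon.

By~\eqref{eq:lp}, we may glue the sides labeled $(e,e')$ to those labeled $(\bar e',\bar e)$, reversing orientation. This gives a surface $S$ of degree $m$ with immersed boundary, no closed components, and $-\chi(S)=\kappa(x)$. Each polygon has at least two labeled sides, so no component has positive Euler characteristic. Thus $-\chi^-(S)=\kappa(x)$.

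It follows that $\mu$ is the minimum of $\kappa$ on the nonempty rational polyhedron defined by $x\ge0$ and~\eqref{eq:lp} with $m=1$. The minimum is attained at a rational point. Clearing denominators and gluing polygons gives the required surface.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:extremal}]
Let $S$ be the surface from Lemma~\ref{lem:attained}, and let $m$ be its degree. Choose a component $S_1$ with $h_*[\partial S_1]\ne0$. Its boundary circles are nontrivial in $F$, so it is not a disk. Suppose that two distinct components of $\partial\tilde S_1$ map into the same component $T$ of $\tilde\Theta$.

If $S_1$ is an annulus, then its two boundary circles, oriented in parallel, correspond to the same deck transformation of $T$. They are then freely homotopic in $\Theta$. This gives $h_*[\partial S_1]=0$, a contradiction.

So $\chi(S_1)<0$. Join the two boundary components by a properly embedded arc in $\tilde S_1$. Only finitely many nontrivial deck transformations move this arc to meet itself. By residual finiteness, it projects to an embedded arc $\gamma$ in a finite cover $S_2$ of $S_1$, say with $q$ sheets. The arc $\gamma$ is not boundary-parallel, since its lift joins distinct boundary components.

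Join the images of the two endpoints by a path in $T$, and let $\beta$ be its projection to $\Theta$. As $\tilde\Gamma$ is a tree, we may homotope the map $S_2\to\Gamma$ relative to the boundary so that it agrees with $f\circ\beta$ on $\gamma$. Cut $S_2$ along $\gamma$, and extend $h$ by $\beta$ on both copies of $\gamma$. This leaves the boundary class unchanged and raises the Euler characteristic by one. It creates no disk, because $\chi(S_2)<0$ and $\gamma$ is not boundary-parallel. Adding $q$ copies of $S\setminus S_1$, we obtain a surface of degree $qm$ with $-\chi^-=qm\mu-1$. This contradicts the definition of $\mu$.

Hence $\pi_0(\partial\tilde S_1)\to\pi_0(\tilde\Theta)$ is injective. By equivariance, any element of $\ker g_*$ stabilizes every component of $\partial\tilde S_1$. It is therefore a power of a boundary element. Boundary elements have nontrivial image in the torsion-free group $F$, so $\ker g_*$ is trivial and $S_1$ is essential.
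\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\cP$ is a free factor system, then it is represented by the inclusion $f$ of a subgraph in a suitable graph $\Gamma$. In that case $X(f)$ is homotopy equivalent to a graph. This proves (1)$\Rightarrow$(2). Each of (3) and (4) clearly implies (1).

Assume (2). Proposition~\ref{prop:homology} gives a finite cover $\hat f$ that is not injective on $H_1$. Now (3) follows from~\eqref{eq:h2} and the asphericity of $X(\hat f)$. Proposition~\ref{prop:extremal} gives an orientable essential surface over $\hat f$, and hence over $f$. Its double is a closed orientable surface of positive genus, so Lemma~\ref{lem:essential}(ii) proves (4).

If $D(\cP)$ is word-hyperbolic, then it contains no $\Z^2$. So this surface group is hyperbolic, and it is quasiconvex by the same lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyperbolic}]
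Let $f_0\co\Theta_0\to\Gamma$ represent $\cM$. Then $\cP$ is represented by a composition $f\co\Theta\to\Theta_0\to\Gamma$ in which the first map is a surjective finite covering.

Suppose that $\cM$ is not a free factor system. Propositions~\ref{prop:homology} and~\ref{prop:extremal} give an orientable essential surface $S$ over $f_0$. If $S$ were an annulus, a nontrivial element of $F$ would stabilize two components of $\tilde\Theta_0$, contrary to malnormality. So $\chi(S)<0$.

By Hall's theorem, there is a finite-index normal subgroup $N$ of $F$ such that $N\cap M_j\le P_i$ whenever $P_i$ replaces $M_j$. Let $S'$ be the cover of $S$ corresponding to $g_*^{-1}(N)$. Its boundary lifts to $\Theta$. Distinct boundary components of its universal cover lie over distinct components of $\tilde\Theta_0$, so $S'$ is essential over $f$. Lemma~\ref{lem:essential}(ii) now gives a hyperbolic surface group in $D(\cP)$.

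Conversely, suppose that $\cM$ is a free factor system. We may take $\Theta_0$ to be a subgraph of $\Gamma$. Then $D(\cP)$ is a free product of a free group and of doubles of the groups $M_j$ along finite-index subgroups. Each of these doubles is virtually a direct product of two free groups, as one sees by passing to a finite-index normal subgroup of $M_j$ contained in all its edge groups. A subgroup of such a product that contains no $\Z^2$ meets one factor trivially, and so is free. By the Kurosh subgroup theorem, $D(\cP)$ contains no hyperbolic surface group.
\end{proof}

\section{Balanced Lists of Cycles and Proof of Theorem~\ref{thm:tiling}}\label{sec:tiling}

\subsection{Whitehead graphs}
Fix a basis of $F$, and let $U$ be a finite list of nontrivial cyclically reduced words. The list is \emph{minimal} if no automorphism of $F$ shortens its total cyclic length. It is \emph{diskbusting} if there is no nontrivial decomposition $F=A\ast B$ with each word conjugate into $A$ or $B$. It is \emph{polygonal} if there is a closed surface, tiled by $m$ polygons and of Euler characteristic less than $m$, whose $1$-skeleton immerses in the bouquet of circles so that each polygon reads a nontrivial power of a word in $U$.

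The vertices of the \emph{Whitehead graph} $W(U)$ are the generators and their inverses. Each cyclic subword $xy$ of a word in $U$ contributes an edge joining $x$ to $y^{-1}$. There are no loops, and the degree of a generator is its number of occurrences.

We write $\delta(Y)$ for the set of edges with exactly one end in a vertex set $Y$. Each occurrence of $v^{\pm1}$ in $U$ matches an edge of $\delta(v)$ with an edge of $\delta(v^{-1})$, and this defines a bijection $\sigma_v\co\delta(v)\to\delta(v^{-1})$. A \emph{cycle} is a connected $2$-regular subgraph, possibly of length two. A finite list of cycles is \emph{balanced} if
\begin{enumerate}[(i)]
\item some cycle in it has length at least three, and
\item for all $v$ and all distinct $e,e'\in\delta(v)$, as many of its cycles contain $\{e,e'\}$ as contain $\{\sigma_ve,\sigma_ve'\}$.
\end{enumerate}

\begin{PROP}[{\cite[Proposition 7 and Lemma 10]{KO}}]\label{prop:ko}
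Let $F$ have rank at least two.
\begin{enumerate}[(i)]
\item $U$ is minimal and diskbusting if and only if $W(U)$ is connected and each vertex $v$ is joined to $v^{-1}$ by $\deg(v)$ edge-disjoint paths.
\item $U$ is polygonal if and only if $W(U)$ has a balanced list of cycles.
\end{enumerate}
\end{PROP}

For the rest of this section, $U$ is minimal and diskbusting and $G=W(U)$. The graph $G$ has no cut vertex. Indeed, an edge from $v$ to a component of $G-v$ not containing $v^{-1}$ cannot begin a path from $v$ to $v^{-1}$. As $G$ has at least four vertices, it follows that $G$ has no bridge and that every vertex has at least two neighbors.

A \emph{fractional cover} of $G$ assigns nonnegative weights to the cycles so that the cycles through each edge have total weight one. For distinct $e,e'\in\delta(v)$, let $t_v(e,e')$ be the total weight of the cycles containing both. Then
\begin{equation}\label{eq:rows}
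\sum_{e'\in\delta(v)\setminus\{e\}}t_v(e,e')=1\qquad\text{for every }e\in\delta(v).
\end{equation}
So $t_v\equiv1$ if $\deg(v)=2$, and $t_v\equiv1/2$ if $\deg(v)=3$. To prove that $U$ is polygonal, it therefore suffices to find a rational fractional cover that uses a cycle of length at least three and satisfies
\begin{equation}\label{eq:balance}
t_v(e,e')=t_{v^{-1}}(\sigma_ve,\sigma_ve')
\end{equation}
at the vertices of degree at least four.

\subsection{One large degree}
For a vertex set $T$ of even size, a \emph{$T$-join} is a set of edges whose vertices of odd degree are exactly those of $T$. Kim and Oum treated regular graphs by taking symmetric differences of perfect matchings. We follow their argument with $T$-joins in place of matchings.

\begin{THM}[Edmonds and Johnson~\cite{EJ}; see~{\cite[Chapter 29]{Schrijver}}]\label{thm:ej}
A vector $x\in[0,1]^{E(G)}$ is a convex combination of incidence vectors of $T$-joins if and only if
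\[
\sum_{e\in\delta(Y)\setminus Z}x_e+\sum_{e\in Z}(1-x_e)\ge1
\]
for all $Y\subseteq V(G)$ and $Z\subseteq\delta(Y)$ with $\abs{Y\cap T}+\abs{Z}$ odd.
\end{THM}

\begin{LEM}\label{lem:join}
Let $k\ge4$. If $G$ has a vertex of degree $k$ and all its degrees lie in $\{2,3,k\}$, then $U$ is polygonal.
\end{LEM}

\begin{proof}
Let $T$ be the set of vertices of degree $k$; it is closed under inversion. We verify the inequalities of Theorem~\ref{thm:ej} for the constant vector $1/k$.
\begin{itemize}
\item If $Z$ is empty, then $\abs{Y\cap T}$ is odd. So $Y$ separates some $v\in T$ from $v^{-1}$, and $\abs{\delta(Y)}\ge k$.
\item If $\abs{Z}=1$, then $\delta(Y)$ has another edge because $G$ has no bridge. The left side is at least $1/k+(1-1/k)$.
\item If $\abs{Z}\ge2$, then the left side is at least $2(1-1/k)$.
\end{itemize}
Hence there are $T$-joins $J_1,\ldots,J_N$, with repetitions allowed, such that each edge lies in exactly $N/k$ of them. At a vertex of $T$, their degrees are odd and have average one. So each $J_i$ has degree exactly one there.

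For each ordered pair $(i,j)$, the symmetric difference $J_i\triangle J_j$ has only even degrees. Split it into edge-disjoint cycles, and collect all these cycles. Each edge lies in $2(N/k)(N-N/k)$ of them. Two distinct edges at a vertex of $T$ lie on a common cycle from $J_i\triangle J_j$ exactly when one belongs to $J_i$ and the other to $J_j$. This happens for $2(N/k)^2$ ordered pairs.

After scaling, we have a rational fractional cover with $t_v\equiv1/(k-1)$ for all $v\in T$. So~\eqref{eq:balance} holds. Finally, a vertex of $T$ has two nonparallel edges, and a cycle containing both has length at least three.
\end{proof}

\subsection{Degrees at most four}
If $\deg(v)=4$, there are three ways to divide $\delta(v)$ into two pairs; call them the \emph{pairings} at $v$. For a pairing $\tau=\{e_1e_2\mid e_3e_4\}$, equation~\eqref{eq:rows} implies $t_v(e_1,e_2)=t_v(e_3,e_4)$. Denote this number by $t_v(\tau)$. Then $t_v$ is a probability vector on the three pairings.

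\begin{THM}[Seymour~\cite{Seymour}]\label{thm:seymour}
A nonnegative weighting of the edges of a graph is a nonnegative combination of incidence vectors of cycles if and only if no edge carries more than half the weight of a cut containing it.
\end{THM}

The next proof forbids a pairing by inserting an edge of weight two. This device is familiar from work on compatible cycle decompositions, such as~\cite{FF}.

\begin{LEM}\label{lem:forbid}
Choose a pairing $\tau_v$ at each vertex $v$ of degree four. Then $G$ has a fractional cover with $t_v(\tau_v)=0$ for all such $v$.
\end{LEM}

\begin{proof}
For $\tau_v=\{e_1e_2\mid e_3e_4\}$, split $v$ into a vertex $v'$ incident with $e_1,e_2$ and a vertex $v''$ incident with $e_3,e_4$. Join them by a \emph{heavy} edge of weight two. Give all original edges weight one, and call the resulting graph $G^*$.

We check Seymour's condition for a nonempty cut $\delta(Y)$ of $G^*$. If it has no heavy edge, then it is a cut of $G$, and so has at least two edges. If it has two or more heavy edges, then its weight is at least four, which suffices.

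Suppose that it has exactly one heavy edge $v'v''$. Every vertex of $G$ other than $v$ then lies wholly on one side. By symmetry, we may assume that $v'\in Y$ and that $v^{-1}$ lies outside $Y$. Of the four edge-disjoint paths from $v$ to $v^{-1}$ in $G$, two start with $e_1$ and $e_2$. Neither returns to $v$, so each contains an original edge of the cut. Thus the cut again has weight at least four.

By Theorem~\ref{thm:seymour}, the weighting is a positive combination of cycles of $G^*$. At each of $v'$ and $v''$, the heavy edge carries half the incident weight. So every one of these cycles that meets $v'$ or $v''$ uses the heavy edge. Contracting the heavy edges therefore turns them into cycles of $G$, none of which contains $\{e_1,e_2\}$ or $\{e_3,e_4\}$.
\end{proof}

\begin{LEM}\label{lem:median}
If $G$ has maximum degree at most four, then it has a rational fractional cover satisfying~\eqref{eq:balance}.
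\end{LEM}

\begin{proof}
The fractional covers form a rational polytope $Q$, which is nonempty by Lemma~\ref{lem:forbid}. Identify the pairings at $v$ with those at $v^{-1}$ by means of $\sigma_v$. Consider the linear map on $Q$ that records $t_v-t_{v^{-1}}$ for each generator $v$ of degree four. It suffices to show that its image contains zero, since the preimage of zero is then a nonempty rational polytope.

Suppose not. A separating hyperplane gives real functions $\phi_v$ on the pairings, with $\phi_{v^{-1}}=-\phi_v$, such that
\begin{equation}\label{eq:sep}
\sum_{\deg(v)=4}\ \sum_\tau\phi_v(\tau)\,t_v(\tau)>0
\end{equation}
for every fractional cover.

Subtract from each $\phi_v$ the median of its three values. The medians at $v$ and $v^{-1}$ are opposite, and $t_v$ and $t_{v^{-1}}$ are probability vectors. So the left side of~\eqref{eq:sep} is unchanged. Now each $\phi_v$ is positive on at most one pairing. By Lemma~\ref{lem:forbid}, some fractional cover gives weight zero to all these pairings at once. For that cover every term in~\eqref{eq:sep} is nonpositive, a contradiction.
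\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tiling}]
For (1), if $G$ is $4$-regular we apply Lemma~\ref{lem:join}. Otherwise, some vertex has degree two or three. It has at least two neighbors, so one of its edges is parallel to no other edge. Every cycle through this edge has length at least three. Clearing denominators in the cover from Lemma~\ref{lem:median} then gives a balanced list, and Proposition~\ref{prop:ko}(ii) applies.

For (2), use Lemma~\ref{lem:join} if some generator occurs at least four times, and use (1) otherwise.
\end{proof}

\section{Final Remarks}

\subsection*{Other vertex groups}
The double of any group is defined in the same way, and Theorem~\ref{thm:main} shows that doubling preserves the alternative in Gromov's question.

\begin{COR}
Let $G$ be a finitely generated group that is virtually free or contains a surface group. Then the same holds for the double of $G$ along any finite list of finitely generated subgroups. In particular, it holds for every iterated double of a finitely generated virtually free group.
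\end{COR}

\begin{proof}
The double contains $G$, so we may assume that $G$ has a free subgroup $F$ of finite index. The double retracts onto $G$ by identifying the two vertex groups and killing the stable letters. The preimage of $F$ is the double of $F$ along the subgroups $F\cap gP_ig^{-1}$, where $g$ runs over representatives of $F\backslash G/P_i$ for each $i$. Apply Theorem~\ref{thm:main}.
\end{proof}

\subsection*{Doubles that are not word-hyperbolic}
The surface group in Theorem~\ref{thm:main}(4) cannot always be taken hyperbolic, even when the double is one-ended. If $P$ is a proper finite-index subgroup of a nonabelian $F$, then $F\ast_PF$ is virtually a product of two infinite free groups. Theorem~\ref{thm:hyperbolic} shows that it contains no hyperbolic surface group. We do not characterize the doubles containing hyperbolic surface groups beyond the lists covered by that theorem.

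\subsection*{What remains open}
We have not answered Question~\ref{que:gromov} for all graphs of free groups. That would settle it for all cubulated hyperbolic groups~\cite[Appendix A]{CalWil}. The obstacle is that Proposition~\ref{prop:extremal} controls the boundary of a surface only up to homology. In a double, the mirror image supplies a second surface with exactly the same boundary. In a general amalgam $F\ast_PF'$, our argument gives an essential surface on each side where $P$ is not a free factor, but no way to match their boundaries.

Nor have we settled the Tiling Conjecture. For example, Theorem~\ref{thm:tiling} does not apply when one generator occurs four times and another five times.

\end{document}
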